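\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{quoted}{[T3, Theorem 2 and Corollary]}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bX}{\mathbf X}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}

\title{The Optimal Error Term for Decomposable Form Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an integral decomposable form of finite type, of degree $d$ in $n$ variables. We show that the number of integer solutions of $|F(\bx)|\le m$ differs from the volume of the set of real solutions by $O(m^{(n-1)/d})$, with a constant depending only on $n$ and $d$. This is best possible, and it proves a conjecture of Thunder. We also find the optimal uniform error term for forms of essentially finite type. For a fixed form of finite type and degree at least $3$ we lower the exponent by a further $1/d^2$, which is best possible for binary forms.
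\end{abstract}

\maketitle

\section*{Introduction}

Let $F(\bX)\in\Z[\bX]$ be a decomposable form of degree $d$ in $n\ge2$ variables, that is, a non-zero product $L_1\cdots L_d$ of linear forms with complex coefficients. Our subject is the number $N_F(m)$ of points $\bx\in\Z^n$ with
\begin{equation}\label{main}
|F(\bx)|\le m,
\end{equation}
where $m\ge1$. The real solutions fill a region of volume $m^{n/d}V(F)$, where $V(F)$ is the volume for $m=1$. One says that $F$ is of \emph{finite type} if $V(F|_W)$ is finite for every non-zero rational subspace $W\subseteq\R^n$. We write $N_F^*(m)$ for the number of integer solutions of \eqref{main} with $F(\bx)\ne0$, and put
$$E_F(m)=N_F^*(m)-m^{n/d}V(F).$$
A form of finite type has no non-trivial rational zero, so in that case $N_F(m)=N_F^*(m)+1$.

Mahler [M] proved that $E_F(m)\ll_F m^{1/(d-1)}$ for irreducible binary forms with $d\ge3$. Thunder [T1] showed that $N_F(m)$ is finite for all $m$ exactly when $F$ is of finite type, and that then
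\begin{equation}\label{old}
E_F(m)\ll_{n,d} m^{\frac{n-1}{d-a(F)}}(1+\log m)^{n-2}\,\mathcal H(F)^{c(F)}.
\end{equation}
Here $1\le a(F)<d/n$, the exponent $c(F)$ is bounded in terms of $n$ and $d$, and $\mathcal H(F)$ is the product of the Euclidean norms of the $L_i$. In [T3] he removed the growth with the height under additional hypotheses. His result involves the infimum $\mathfrak m(F)$ of $\mathcal H(F\circ T)$ over real $T$ of determinant $\pm1$. It also involves a parameter $a'(F)\in[1,d/n]$, which is less than $d/n$ if $\gcd(n,d)=1$.

\begin{quoted}
Let $F$ be of finite type. If $a'(F)<d/n$ and $\mathfrak m(F)\le m^{1/n}$, then
$$E_F(m)\ll_{n,d} m^{\frac{n-1}d}\left(\frac m{\mathfrak m(F)^n}\right)^{\frac{(n-1)a'(F)}{d(d-a'(F))}}(1+\log m)^{n-2}.$$
If $\gcd(n,d)=1$, then $E_F(m)\ll_{n,d} m^{n/(d+(n-1)^{-2})}(1+\log m)^{n-2}$ for all $m\ge 1$.
\end{quoted}

Later work has widened the scope of these estimates: Liu [L] treated $p$-adic inequalities, and Stewart [St] treated forms with rational zeros. As far as we know, the error terms for general forms of finite type have not been improved. Our first theorem shows that in the first bound quoted from [T3] one may delete both hypotheses and every factor except $m^{(n-1)/d}$. Let $\mu(F)$ be the least non-zero value of $|F|$ on $\Z^n$.

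\begin{theorem}
Let $F$ be of finite type. Then for all $m\ge1$
$$|N_F(m)-m^{n/d}V(F)|\ll m^{(n-1)/d}.$$
More precisely,
$$E_F(m)\ll \big(m/\mu(F)\big)^{(n-1)/d}\big(1+\log\mu(F)\big)^{n-1}.$$
The implicit constants depend only on $n$ and $d$.
\end{theorem}

The bound $m^{(n-1)/d}$ is best possible for every pair $d>n\ge2$; see Section 5. The following immediate consequence was conjectured in the introduction of [T3].

\begin{corollary}
If $F$ is of finite type and $V(F)\ll m^{-1/d}$, then $N_F(m)\ll m^{(n-1)/d}$.
\end{corollary}

Following Stewart, call $F$ \emph{of essentially finite type} if $V(F|_W)$ is finite for every rational subspace $W$ on which $F$ does not vanish identically. (The extra condition in the definition in [St] follows from $V(F)<\infty$.) Every binary form with $d\ge3$ and non-zero discriminant is an example. Stewart extended \eqref{old} to this class, with a second error term that also depends on the height. It turns out that the size of the error is decided by the rational linear factors of $F$. Let $s(F)$ be the largest multiplicity of such a factor, with $s(F)=0$ if there is none. We shall see that $s(F)<d/n$.

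\begin{theorem}
Let $F$ be of essentially finite type and put $s=s(F)$. Then $V(F)\ll1$, and for all $m\ge1$
$$E_F(m)\ll\begin{cases}m^{(n-1)/d}&\text{if }s=0,\\ m^{(n-1)/(d-s)}(1+\log m)^{n-2}&\text{if }s\ge1.\end{cases}$$
In particular $N_F^*(m)\ll m^{n/d}$. The implicit constants depend only on $n$ and $d$. If $s\ge1$, then
$$\liminf_{m\to\infty}\,m^{-(n-1)/(d-s)}E_F(m)<0.$$
\end{theorem}

So when $s\ge1$ the exponent of $m$ is exact for each individual form. The power of the logarithm cannot be lowered in general either. When $s=0$, on the other hand, the uniform bound is never the true order for an individual form.

\begin{theorem}
Let $F$ be of essentially finite type with $s(F)=0$ and $d\ge3$. Then
$$E_F(m)\ll_F m^{\frac{n-1}d-\frac1{d^2}}.$$
\end{theorem}

For irreducible binary forms this replaces Mahler's exponent $1/(d-1)$ by $1/d-1/d^2$. The latter exponent is classical for the bounded region belonging to $X^d+Y^d$ with $d$ even, where it is known to be exact [R]. We show that it is exact for $X^d+2Y^d$ for every $d\ge3$. For $n\ge3$ we have not determined the best exponent in Theorem 3. We show only that $1/d^2$ cannot in general be replaced by $2(n-1)^3/d^2$.

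To prove these results we cut $\R^n$ into cones on which all the ratios $|L_i/L_j|$ are essentially constant. Each cone carries a norm, and the error in counting its lattice points is controlled by the successive minima of that norm. The main point is that only $\ll(1+\log K)^{n-1}$ of these norms admit an integer point with $F\ne0$ of length at most $K$, whatever the height of $F$. The errors of the cones therefore form a convergent series.

Several ingredients come from earlier work. Rescaling the factors to equal size and then using successive minima is the device of [T1, Lemma 6], which goes back to Schmidt and was adapted to rational zeros in [St]. Lemma 1 is a variant of the Proposition and Lemma 5 of [T1]. We treat large solutions as in [T1], by the quantitative subspace theorem and induction on $n$. Proposition 1 is related to [T2, Theorem 4], which confines the solutions to boundedly many subspaces when the height is large.

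From here on, implicit constants depend only on $n$ and $d$ unless we indicate otherwise. Those in the upper bounds of Theorems 1 and 2 are effective. Our proof of Theorem 3 is not.

\section{Preparatory Lemmas}

We write $\|\cdot\|$ for the Euclidean norm and $|\cdot|$ for the maximum norm. For a real vector $\bu$, let $\av\bu$ be the mean of its coordinates and let $\omega(\bu)=\max u_i-\min u_i$.

\begin{lemma}
Let $F=L_1\cdots L_d$ be a real decomposable form in $n\ge1$ variables with $V(F)$ finite.

\textup{(a)} If $k$ of the factors span a space of dimension $r$, $1\le r<n$, which is closed under complex conjugation, then $k<rd/n$. In particular $L_1,\dots,L_d$ have rank $n$.

\textup{(b)} Let $\bu\in\R^d$, and suppose that the span of $\{L_i:u_i\le c\}$ is closed under complex conjugation for every $c$. Then there are linearly independent $L_{i_1},\dots,L_{i_n}$ with
$$u_{i_1}+\dots+u_{i_n}\le n\av\bu-\omega(\bu)/d.$$
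\end{lemma}

\begin{proof}
(a) Choose coordinates $(\by,\bz)\in\R^r\times\R^{n-r}$ such that the $k$ factors depend only on $\by$. If $k\ge rd/n$, then for $\|\by\|\le1\le\|\bz\|$ we have
$$|F|\ll_F\|\by\|^k\|\bz\|^{d-k}\le\big(\|\by\|^r\|\bz\|^{n-r}\big)^{d/n}.$$
So $F$ is bounded on the set $\|\bz\|\ge1$, $\|\by\|^r\|\bz\|^{n-r}\le1$. This set has infinite volume, a contradiction.

(b) Arrange that $u_1\le\dots\le u_d$. Let $r_k$ be the rank of $L_1,\dots,L_k$, with $r_0=0$, and let $i_1,\dots,i_n$ be the indices $k$ with $r_k>r_{k-1}$. Partial summation gives
$$u_{i_1}+\dots+u_{i_n}-n\av\bu=-\sum_{k=1}^{d-1}\Big(r_k-\frac{nk}d\Big)(u_{k+1}-u_k).$$
If $u_{k+1}>u_k$, then $r_k-nk/d$ is positive: by (a) if $r_k<n$, and trivially if $r_k=n$. It is then at least $1/d$.
\end{proof}

From now on $F$ is integral and of essentially finite type. Fix $\bx_0\in\Z^n$ with $F(\bx_0)\ne0$. Changing the sign of $F$ if necessary, we may assume $F(\bx_0)>0$ and scale the factors so that $L_i(\bx_0)=F(\bx_0)^{1/d}$. Then the $L_i$ have algebraic coefficients, and there is an involution $i\mapsto i'$ with $L_{i'}=\overline{L_i}$. Put $f(\bx)=|F(\bx)|^{1/d}$, and for real $\bx$ with $F(\bx)\ne0$ put
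$$\tau(\bx)=(\tau_1(\bx),\dots,\tau_d(\bx)),\qquad \tau_i(\bx)=\log\frac{|L_i(\bx)|}{f(\bx)}.$$
Thus $\av{\tau(\bx)}=0$.

Let $\TT$ be the set of $\bt\in\Z^d$ such that $t_i=t_{i'}$ for all $i$ and $|\tau(\bx)-\bt|\le1$ for some real $\bx$. For $\bt\in\TT$ we have $|\av\bt|\le1$. We define
$$L_i^\bt=e^{\av\bt-t_i}L_i,\qquad \|\bx\|_\bt=\max_i|L_i^\bt(\bx)|.$$
This is a norm on $\R^n$ by Lemma 1(a). Since $F=\prod L_i^\bt$, we always have $f(\bx)\le\|\bx\|_\bt$. Moreover
\begin{equation}\label{cell}
e^{-2}f(\bx)\le|L_i^\bt(\bx)|\le e^2f(\bx)\quad\text{for all $i$, if }|\tau(\bx)-\bt|\le1.
\end{equation}

The next lemma is a uniform version of the familiar fact that the logarithmic image of a linear space stays near a polyhedral complex.

\begin{lemma}
A cube of side $N\ge1$ in $\R^d$ contains $\ll N^{n-1}$ points of $\TT$. Of these, $\ll N^{n-2}$ have a prescribed value in a given coordinate.
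\end{lemma}

\begin{proof}
For each minimal set $S$ of indices such that the $L_i$, $i\in S$, are linearly dependent, fix a relation $\sum_{i\in S}c_{S,i}L_i=0$ with non-zero coefficients. At any point, the moduli of the two largest terms of this relation differ by a factor of at most $n$. So for each $\bt\in\TT$ and each $S$ there are distinct $i,j\in S$ with
$$t_i-t_j=\log|c_{S,j}/c_{S,i}|+O(1).$$
There are $\ll1$ ways of choosing one pair in every $S$, and we may fix the choice.

Regard the chosen pairs as the edges of a graph on $\{1,\dots,d\}$. Any $n+1$ vertices contain a set $S$, hence an edge, so the graph has at most $n$ components. Within a component, one coordinate of $\bt$ determines the others up to $O(1)$. Since $|\av\bt|\le1$, the coordinates in any one component are determined up to $O(1)$ by those outside it. Both assertions follow.
\end{proof}

For $\bt\in\TT$, let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $\Z^n$ with respect to $\|\cdot\|_\bt$. Choose linearly independent integer points $\ba_j$ with $\|\ba_j\|_\bt=\lambda_j$, and let $A_j$ be the real span of $\ba_1,\dots,\ba_j$. An integer point of norm less than $\lambda_{j+1}$ lies in $A_j$.

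There is a basis $\bb_1,\dots,\bb_n$ of $\Z^n$ with $\bb_j\in A_j$ and $\|\bb_j\|_\bt\le j\lambda_j$ (see [C, Chaps.~V and VIII]). By Cramer's rule and Minkowski's second theorem it satisfies
\begin{equation}\label{basis}
\|y_1\bb_1+\dots+y_n\bb_n\|_\bt\asymp\max_j\lambda_j|y_j|\qquad(\by\in\R^n).
\end{equation}
Let $d_j$ be the number of indices $i$ such that $L_i$ does not vanish identically on $A_j$. Thus $0=d_0<d_1\le\dots\le d_n=d$, and $d_{n-1}\ge d-s(F)$. Put
$$\Delta=\prod_{j=1}^n\lambda_j^{d_j-d_{j-1}},\qquad \nu=\min\{\|\bx\|_\bt:\bx\in\Z^n,\ F(\bx)\ne0\}.$$
All of these depend on $\bt$, and $\nu\ge\mu(F)^{1/d}\ge1$. Finally, put
$$\sigma=\frac{d(n-1)}{d-s(F)}.$$
Lemma 1(a) gives $s(F)<d/n$, so that
\begin{equation}\label{sigma}
n-1+1/d\le\sigma\le n-1/d\qquad\text{if }s(F)\ge1.
\end{equation}

\begin{lemma}
For every $\bt\in\TT$ we have $\Delta\ge1$, and the following hold.

\textup{(a)} If $d_k=d$, then $\lambda_k\ge1$, $\lambda_k\gg\nu$, and $\lambda_1\cdots\lambda_k\ge\lambda_k^{1/(d-1)}\gg\nu^{1/d}$.

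\textup{(b)} $\lambda_1\cdots\lambda_{n-2}\lambda_n\gg\nu^{1/d}$.

\textup{(c)} $\lambda_1\cdots\lambda_n\ge\lambda_n^{n-\sigma}\Delta^{1/d}$.

\textup{(d)} Suppose $L_i=\gamma P$ vanishes on $A_{n-1}$, where $P$ is a primitive integral linear form. Then $t_i=\log(|\gamma|/\lambda_n)+O(1+\log\Delta)$.
\end{lemma}

\begin{proof}
Let $j(i)$ be the least $j$ with $L_i(\ba_j)\ne0$. The lexicographically leading coefficient of the polynomial $F(y_1\ba_1+\dots+y_n\ba_n)$ is the non-zero integer $c=\prod_iL_i^\bt(\ba_{j(i)})$. Each factor satisfies $|L_i^\bt(\ba_{j(i)})|\le\lambda_{j(i)}$, and $\prod_i\lambda_{j(i)}=\Delta$. Hence
$$1\le|c|\le\Delta\qquad\text{and}\qquad \lambda_{j(i)}/\Delta\le|L_i^\bt(\ba_{j(i)})|\le\lambda_{j(i)}.$$
In (d) we have $j(i)=n$. By Gauss's lemma $F/P$ is integral, so $P(\ba_n)$ divides $c$ and $1\le|P(\ba_n)|\le\Delta$. Now (d) follows from $L_i^\bt(\ba_n)=e^{\av\bt-t_i}\gamma P(\ba_n)$.

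Next we claim that
\begin{equation}\label{dj}
jd/d_j\le j+1-1/(d-1)\qquad(1\le j<n).
\end{equation}
This is clear if $d_j=d$. Otherwise $W=A_j+\R\bx_0$ has dimension $j+1$ and $V(F|_W)$ is finite. On $W$, the $d-d_j$ factors which vanish on $A_j$ are multiples of a single real form. Lemma 1(a) gives $d-d_j<d/(j+1)$, that is, $jd\le(j+1)d_j-1$. This proves \eqref{dj}.

Suppose $d_k=d$. Then $\lambda_k^d\ge\Delta\ge1$. Also $F$ is non-zero at some point $\sum_{j\le k}y_j\ba_j$ with $y_j\in\{0,\dots,d\}$, so $\nu\ll\lambda_k$. With $\rho_j=\lambda_{j+1}/\lambda_j\ge1$ we have
\begin{equation}\label{rho}
\prod_{j<k}\rho_j^{d_j/d}=\lambda_k\Delta^{-1/d},\qquad \lambda_1\cdots\lambda_k=\lambda_k^k\prod_{j<k}\rho_j^{-j}.
\end{equation}
By \eqref{dj}, $j\le(k-1/(d-1))\,d_j/d$ for $j<k$. Therefore $\prod_{j<k}\rho_j^j\le\lambda_k^{k-1/(d-1)}$, which gives (a).

For (b) and (c) we use \eqref{rho} with $k=n$. The product in (b) equals $\lambda_n^{n-1}\prod_{j<n}\rho_j^{-\min(j,n-2)}$. By \eqref{dj} and $d_{n-1}\ge d_{n-2}$ we have $\min(j,n-2)\le(n-1-1/(d-1))\,d_j/d$ for all $j<n$. So this product is at least $\lambda_n^{1/(d-1)}\gg\nu^{1/d}$.

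Finally, $j\le\sigma d_j/d$ for all $j<n$: by \eqref{dj} if $j\le n-2$, and by the definition of $\sigma$ if $j=n-1$. Hence $\lambda_1\cdots\lambda_n\ge\lambda_n^{n-\sigma}\Delta^{\sigma/d}$, and (c) follows as $\sigma\ge1$.
\end{proof}

We need a simple form of Davenport's principle [D].

\begin{lemma}
Let $k\le n$, and let $S$ be a Borel subset of the box $|y_j|\le Y_j$ in $\R^k$ which meets every line in a union of $\ll1$ intervals. Then
$$\#(S\cap\Z^k)-\vol(S)\ll\sum_{j=1}^k\prod_{i\ne j}(1+Y_i).$$
\end{lemma}

\begin{proof}
Replace counting measure by Lebesgue measure in one coordinate at a time. The $j$th replacement costs $O(1)$ on each line in the $j$th direction. The remaining coordinates range over a set of measure $\ll\prod_{i\ne j}(1+Y_i)$.
\end{proof}

We use the quantitative subspace theorem in the following form. Here $H(M)$ is the absolute height of the coefficient vector of $M$, with Euclidean norms at the infinite places.

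\begin{lemma}[{[E, Corollary]}]
Let $M_1,\dots,M_n$ be linearly independent linear forms in $n$ variables, each with coefficients in a number field of degree at most $D$, and let $0<\delta<1$. The primitive $\bz\in\Z^n$ with $\|\bz\|\ge\max_iH(M_i)$ and
$$|M_1(\bz)\cdots M_n(\bz)|<|\det(M_1,\dots,M_n)|\cdot\|\bz\|^{-\delta}$$
lie in at most $2^{60n^2}\delta^{-7n}\log4D\,\log\log4D$ proper rational subspaces.
\end{lemma}

The last two lemmas are needed only for Theorem 3. The first is Schmidt's strong subspace theorem.

\begin{lemma}[{[S, Chap.~VI, Theorem 3A]}]
Let $K_1,\dots,K_n$ be linearly independent linear forms with real algebraic coefficients. Let $c_1,\dots,c_n$ be real numbers with sum $0$, and let $1\le k<n$ and $\delta>0$. Suppose that the successive minima of the parallelepiped $|K_j(\bx)|\le Q^{c_j}$, $1\le j\le n$, satisfy $\lambda_k(Q)<Q^{-\delta}\lambda_{k+1}(Q)$ for all $Q$ in an unbounded set of positive numbers. Then there is a rational subspace of dimension $k$ in which the first $k$ minima are attained for all $Q$ in an unbounded subset.
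\end{lemma}

The second is van der Corput's estimate for sums of $\psi(z)=z-\lfloor z\rfloor-\frac12$; see [K, Chap.~2].

\begin{lemma}
Let $N\ge1$ and $\Lambda>0$. If $h$ is a real $C^2$ function on an interval $J$ of length at most $N$, and $\Lambda\le|h''|\le2\Lambda$ on $J$, then
$$\sum_{y\in J\cap\Z}\psi(h(y))\ll N\Lambda^{1/3}+\Lambda^{-1/2}.$$
\end{lemma}

\section{Intermediate Results}

The uniformity in $F$ comes from the following proposition.

\begin{proposition}
Let $m\ge3$. The points $\tau(\bx)$, for $\bx\in\Z^n$ with $0<|F(\bx)|\le m$, lie in $\ll1$ cubes of side $\log m$.
\end{proposition}

\begin{proof}
Call such points $\bx$ solutions. Rescaling the factors of $F$ only translates $\tau$, so the assertion does not depend on the factorization. We use induction on $n$, starting from $n=1$, where $\tau$ is constant. The restriction of $F$ to a rational subspace $W$, written in a basis of $W\cap\Z^n$, is either zero or of essentially finite type. By the induction hypothesis we may therefore discard the solutions in any $\ll1$ proper rational subspaces. In particular we may assume that there are $n$ linearly independent solutions.

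Let $D$ be the infimum of $\max_{j,k}|\tau(\bx_j)-\tau(\bx_k)|$ over all linearly independent solutions $\bx_1,\dots,\bx_n$. Fix such solutions for which this maximum is at most $D+1$. Put
$$Q=me^D,\qquad a=F(\bx_1),\qquad I=|\det(\bx_1,\dots,\bx_n)|,\qquad K_i=L_i/L_i(\bx_1).$$
For $\by\in\Z^n$ the polynomial $F(T\bx_1-\by)=a\prod_i(T-K_i(\by))$ lies in $\Z[T]$, so $aK_i(\by)$ is an algebraic integer. By unique factorization, the absolute Galois group of $\Q$ permutes the $K_i$. For a solution $\bx$ we put $\bu=\tau(\bx)-\tau(\bx_1)$. Then
\begin{equation}\label{Ki}
|K_i(\bx)|=e^{u_i}f(\bx)/f(\bx_1),\qquad m^{-1/d}\le f(\bx)/f(\bx_1)\le m^{1/d}.
\end{equation}

Consider the forms $M_i(\bz)=aK_i(z_1\bx_1+\dots+z_n\bx_n)$. Their coefficients are algebraic integers in a field of degree at most $d!$. By \eqref{Ki}, all conjugates of these coefficients have modulus at most $Q^3$. Hence $H(M_i)\le\sqrt n\,Q^3$. If $L_{i_1},\dots,L_{i_n}$ are linearly independent, then
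$$\det(M_{i_1},\dots,M_{i_n})=\pm I\det(aK_{i_1},\dots,aK_{i_n}).$$
This is $I$ times a non-zero algebraic integer, and all its conjugates have modulus at most $n!\,Q^{3n}$. Taking norms, we obtain
\begin{equation}\label{minors}
\log I\ll\log Q,\qquad \log|\det(M_{i_1},\dots,M_{i_n})|=O(\log Q).
\end{equation}

Given a solution $\bx$, let $\bz$ be the primitive integer point with $\sum z_j\bx_j=r\bx$ for some $r>0$. Since $I\bx$ is an integral combination of the $\bx_j$, we have $r\le I$. Since $|F(r\bx)|\ge1$, we have $r\ge m^{-1/d}$. So \eqref{Ki}, \eqref{minors} and Cramer's rule give
$$\log|M_i(\bz)|=u_i+O(\log Q),\qquad\log\|\bz\|=\max_iu_i+O(\log Q).$$
As $\av\bu=0$, we have $\omega(\bu)/d\le\max_iu_i\le|\bu|\le\omega(\bu)$. Complex conjugate forms $K_i$ have the same $u_i$, so Lemma 1(b) supplies linearly independent $M_{i_1},\dots,M_{i_n}$ with
$$\log\frac{|M_{i_1}(\bz)\cdots M_{i_n}(\bz)|}{|\det(M_{i_1},\dots,M_{i_n})|}\le-\frac{\omega(\bu)}d+O(\log Q).$$
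If $\omega(\bu)\ge C\log Q$ for a sufficiently large $C=C(n,d)$, then $\bz$ satisfies the hypotheses of Lemma 5 with $\delta=1/(2d)$. These solutions lie in $\ll1$ proper rational subspaces, and we discard them.

The remaining solutions satisfy $|\tau(\bx)-\tau(\bx_1)|\le C(D+\log m)$. If $D\le\log m$, we are done. If $D>\log m$, their images under $\tau$ lie in $\ll1$ cubes of side $D/2$. By the definition of $D$, the solutions belonging to one such cube span a proper subspace. So they too may be discarded.
\end{proof}

\begin{proposition}
For $K\ge1$ there are $\ll(1+\log K)^{n-1}$ points $\bt\in\TT$ with $\nu\le K$. Of these, $\ll(1+\log K)^{n-2}$ have a prescribed value in a given coordinate. For $\alpha>0$ we have
\begin{equation}\label{sum}
\sum_{\bt\in\TT}\nu^{-\alpha}\ll_\alpha\mu(F)^{-\alpha/d}\big(1+\log\mu(F)\big)^{n-1}\ll_\alpha1.
\end{equation}
\end{proposition}

\begin{proof}
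If $\nu\le K$, there is an $\bx\in\Z^n$ with $1\le f(\bx)\le\|\bx\|_\bt\le K$. The numbers
$$\tau_i(\bx)-t_i+\av\bt=\log\big(|L_i^\bt(\bx)|/f(\bx)\big)$$
are at most $\log K$ and have sum $0$. Hence $|\tau(\bx)-\bt|\le1+d\log K$. By Proposition 1 with $m=3K^d$, all such $\bt$ lie in $\ll1$ cubes of side $1+\log K$, and Lemma 2 gives the first two assertions. For \eqref{sum}, split the sum into the ranges $2^l\le\nu\,\mu(F)^{-1/d}<2^{l+1}$ with $l\ge0$.
\end{proof}

Write $R=m^{1/d}$. The set $0<f(\bx)\le R$ is the disjoint union, over $\bt\in\TT$, of the sets
$$C_\bt(R)=\{\bx\in\R^n:0<f(\bx)\le R,\ \lfloor\tau_i(\bx)\rfloor=t_i\text{ for all }i\}.$$
Put
$$E_\bt(R)=\#(C_\bt(R)\cap\Z^n)-\vol(C_\bt(R)),\qquad Y_j=e^2R/\lambda_j,$$
so that $Y_1\ge\dots\ge Y_n$. By \eqref{cell}, the set $C_\bt(R)$ lies in the ball $\|\bx\|_\bt\le e^2R$. In the coordinates of \eqref{basis}, this ball lies in a box $|y_j|\ll Y_j$. Also $C_\bt(R)$ is defined by $\ll1$ polynomial inequalities of degree at most $2d$, so it meets every line in $\ll1$ intervals.

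\begin{proposition}
Let $R\ge1$ and $\bt\in\TT$, and let $k$ be the number of indices $j$ with $Y_j\ge1$.

\textup{(a)} The ball $\|\bx\|_\bt\le e^2R$ has volume $\ll Y_1\cdots Y_n$. If $d_k<d$, it contains no integer point with $F(\bx)\ne0$. If $d_k=d$, it contains $\ll Y_1\cdots Y_k\ll R^k\nu^{-1/d}$ integer points.

\textup{(b)} We have
$$E_\bt(R)\ll Y_1\cdots Y_{n-1}\min(1,Y_n)+R^{n-1}\nu^{-1/d}.$$
If $d_{n-1}=d$, the first term on the right may be omitted.

\textup{(c)} If $F$ is of finite type, then $E_\bt(R)\ll(R/\nu)^{n-1}$.
\end{proposition}

\begin{proof}
The integer points of the ball lie in $A_k$, and $F$ vanishes on $A_k$ if $d_k<d$. So (a) follows from \eqref{basis} and Lemma 3(a).

If $k=n$, then Lemma 4 gives $E_\bt(R)\ll Y_1\cdots Y_{n-1}$. If $k<n$, we bound the volume and the number of points separately by (a). This proves the estimate in (b). If $d_{n-1}=d$, then $Y_1\cdots Y_{n-1}\ll R^{n-1}\nu^{-1/d}$ by Lemma 3(a).

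In (c) we have $\nu=\lambda_1$. The bounds just used are $Y_1\cdots Y_{n-1}\min(1,Y_n)$ and, when $1\le k<n$, $Y_1\cdots Y_k$. Both are at most $Y_1^{n-1}$.
\end{proof}

For Theorem 3 we need a sharper count, valid when no line has contact of order greater than $d$ with the boundary. We write $\partial_\bv$ for the derivative in the direction $\bv$.

\begin{proposition}
Let $d\ge3$ and $B\ge1$. Let $G$ be a real polynomial on $\R^n$ of degree at most $d$, with coefficients bounded by $B$. Let $\Phi$ be a smooth function supported in $\|\bu\|\le B$, with partial derivatives of order at most $2$ bounded by $B$. Suppose that
\begin{equation}\label{contact}
\|\nabla G(\bu)\|\ge1/B,\qquad\max_{1\le k\le d}|\partial_\bv^kG(\bu)|\ge1/B
\end{equation}
for all $\bu$ in the support of $\Phi$ and all unit vectors $\bv$. If $Y_1,\dots,Y_n\ge Y\ge1$ are arbitrary, then
$$\frac1{Y_1\cdots Y_n}\sum_{G(\bu)\le0}\Phi(\bu)=\int_{G\le0}\Phi+O_B(Y^{-1-1/d}),$$
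where the sum is over the points $\bu=(y_1/Y_1,\dots,y_n/Y_n)$ with $\by\in\Z^n$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $B$. For a $C^2$ function $h$ of compact support, Euler's summation formula gives
\begin{equation}\label{euler}
\sum_{y\le z}h(y)=\int_{-\infty}^zh-\psi(z)h(z)+O\Big(\int|h''|\Big).
\end{equation}
Take $z$ large and treat one coordinate at a time. We see that on our grid the Riemann sum of a function with bounded support and bounded $C^2$ norm has error $O(Y^{-2})$.

By a partition of unity with $\ll1$ terms, we may assume that $\Phi$ is supported in a cube of small side. If $G$ has no zero in this cube, we are done. Otherwise we apply the implicit function theorem. After permuting and reflecting the coordinates, the condition $G(\bu)\le0$ is equivalent on the support of $\Phi$ to $u_n\le g(\bu')$, where $\bu'=(u_1,\dots,u_{n-1})$. Here $g$ is defined on an open cube containing the projection of the support, and its derivatives of order at most $d+1$ are bounded. On the graph of $g$ we have $G=0$, and \eqref{contact} holds there with $2B$ in place of $B$.

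Apply \eqref{euler} to the sum over $y_n$, and then sum over $\bu'$. The left side of the asserted formula becomes
$$\int_{G\le0}\Phi-\frac1{Y_1\cdots Y_n}\sum_{\bu'}\Phi(\bu',g(\bu'))\,\psi(Y_ng(\bu'))+O(Y^{-2}).$$
Fix $u_2,\dots,u_{n-1}$, in one of $\ll Y_2\cdots Y_{n-1}$ ways, and put $\gamma(z)=g(z,u_2,\dots,u_{n-1})$. We shall show that
\begin{equation}\label{psi}
\sum_{y/Y_1\in J}\psi\big(Y_n\gamma(y/Y_1)\big)\ll(Y_1Y_n)^{1/3}+Y_1Y_n^{-1/d}
\end{equation}
for every interval $J$ in the domain of $\gamma$. As $d\ge3$, the right side is $\ll Y_1Y_nY^{-1-1/d}$, so the proposition will follow by partial summation.

Let $c(z)=(z,u_2,\dots,u_{n-1},\gamma(z))$ and $\bv=c'(z)$. Differentiating the identity $G(c(z))=0$ repeatedly gives
$$\partial_\bv^kG(c(z))\ll\max_{2\le l\le d}|\gamma^{(l)}(z)|\qquad(1\le k\le d).$$
By \eqref{contact}, the maximum on the right is $\gg1$. After splitting $J$ into $\ll1$ pieces, we may assume that $|\gamma^{(l)}|\gg1$ throughout $J$ for a single $l$ with $2\le l\le d$.

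Let $\eta_0=Y_n^{-(d-2)/d}$. Suppose first that $l\ge3$. By Rolle's theorem, each of the sets $|\gamma''|\le\eta_0$ and $\eta<|\gamma''|\le2\eta$ in $J$ is a union of $\ll1$ intervals. Taking an $(l-2)$th difference of $\gamma''$, we see that each interval of the first set has length $\ll\eta_0^{1/(l-2)}\le Y_n^{-1/d}$. So this set contributes $\ll1+Y_1Y_n^{-1/d}$ to \eqref{psi}. By Lemma 7 with $\Lambda=\eta Y_n/Y_1^2$, the second set contributes
$$\ll(\eta Y_1Y_n)^{1/3}+Y_1(\eta Y_n)^{-1/2}.$$
Summing over $\eta=2^j\eta_0\ll1$ with $j\ge0$ gives \eqref{psi}. If $l=2$, then $J$ splits into $\ll1$ intervals on which Lemma 7 applies with $\eta\asymp1$, and \eqref{psi} follows again.
\end{proof}

\section{Proof of Theorems 1 and 2}

\begin{proof}[Proof of Theorem 1]
By Proposition 3(c), and \eqref{sum} with $\alpha=n-1$,
$$|E_F(m)|\le\sum_{\bt\in\TT}|E_\bt(R)|\ll R^{n-1}\sum_{\bt\in\TT}\nu^{1-n}\ll\Big(\frac m{\mu(F)}\Big)^{(n-1)/d}\big(1+\log\mu(F)\big)^{n-1}.$$
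The right side is $\ll m^{(n-1)/d}$, and $N_F(m)=N_F^*(m)+1$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
By Proposition 3(a), Lemma 3(a) and \eqref{sum},
$$V(F)\ll\sum_\bt(\lambda_1\cdots\lambda_n)^{-1}\ll\sum_\bt\nu^{-1/d}\ll1.$$
By Proposition 3(b) and \eqref{sum},
\begin{equation}\label{split}
E_F(m)\ll R^{n-1}+\sum_{\bt:\ d_{n-1}<d}Y_1\cdots Y_{n-1}\min(1,Y_n).
\end{equation}
If $s=0$, the last sum is empty and we are done.

Suppose $s\ge1$. Lemma 3(c) gives $Y_1\cdots Y_n\ll R^\sigma Y_n^{n-\sigma}\Delta^{-1/d}$. In view of \eqref{sigma}, each summand in \eqref{split} is therefore
$$\ll R^\sigma\Delta^{-1/d}\min(Y_n,Y_n^{-1})^{1/d}.$$
For integers $a,b\ge0$, consider the $\bt$ in this sum with $2^a\le\lambda_n<2^{a+1}$ and $2^b\le\Delta<2^{b+1}$. For each of them some $L_i$ vanishes on the rational hyperplane $A_{n-1}$. Given $i$, Lemma 3(d) leaves $\ll1+b$ values for $t_i$. Since $\nu\ll2^a$, Proposition 2 shows that there are $\ll(1+b)(1+a)^{n-2}$ such $\bt$. Hence the sum in \eqref{split} is
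$$\ll R^\sigma\sum_{a,b\ge0}(1+b)2^{-b/d}(1+a)^{n-2}\min(2^a/R,R/2^a)^{1/d}\ll R^\sigma(1+\log R)^{n-2}.$$
As $R^\sigma=m^{(n-1)/(d-s)}$, this proves the upper bounds.

For the last assertion we identify the source of the error. Let $P$ run through the primitive integral linear factors of $F$, taken up to sign. Give each hyperplane $P=h$ the measure whose product with $dh$ is Lebesgue measure, and let $\vol_P$ be the sum of these measures over $h\in\Z$. With $S=C_\bt(R)$, we claim that
\begin{equation}\label{slices}
\begin{aligned}
\#(S\cap\Z^n)-\vol_P(S)&\ll Y_1\cdots Y_{n-2}Y_n&&\text{if }A_{n-1}=\ker P,\\
\vol(S)-\vol_P(S)&\ll Y_1\cdots Y_{n-2}Y_n&&\text{if }A_{n-1}\ne\ker P.
\end{aligned}
\end{equation}
Use the coordinates of \eqref{basis}. In the first case $P=\pm y_n$, and $S$ does not meet $y_n=0$. So $S$ meets $\ll Y_n$ of the hyperplanes $P=h$, $h\in\Z$, and if it meets any then all $Y_j\gg1$. Lemma 4, applied in each hyperplane, gives the claim. In the second case $p=P(\bb_j)\ne0$ for some $j<n$. On each line in the direction $\bb_j$, the measure $\vol_P$ replaces length by point masses $1/|p|$ at spacing $1/|p|$. This costs $O(1)$ per line, and $\ll\prod_{i\ne j}Y_i$ in all. This proves \eqref{slices}.

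By Lemma 3(b), the right side of \eqref{slices} is $\ll R^{n-1}\nu^{-1/d}$. If $d_{n-1}<d$, then $A_{n-1}=\ker P$ for exactly one $P$. Otherwise this holds for no $P$, and $E_\bt(R)\ll R^{n-1}\nu^{-1/d}$. In both cases
$$E_\bt(R)=\sum_P\big(\vol_P(S)-\vol(S)\big)+O(R^{n-1}\nu^{-1/d}).$$
We sum over $\bt$ and write $\bx=h\xi$ with $P(\xi)=1$. The result is that for $R\ge1$
\begin{equation}\label{second}
E_F(R^d)=2\sum_P\int_{P=1}\beta\Big(\frac R{f(\xi)}\Big)d\xi+O(R^{n-1}),\qquad \beta(H)=\sum_{1\le h\le H}h^{n-1}-\frac{H^n}n.
\end{equation}

Put $J_P(\alpha)=\int_{P=1}f(\xi)^{-\alpha}d\xi$. The same substitution shows that
$$J_P(\alpha)=\frac\alpha2\int_{f\le1}|P(\bx)|^{\alpha-n}d\bx.$$
Let $\sigma<\alpha\le n$. To estimate the part of this integral over $C_\bt(1)$, integrate first in a coordinate $y_j$ with $P(\bb_j)\ne0$. By Lemma 3(a) and (c), this part is
$$\ll_\alpha\lambda_j^{n-\alpha}(\lambda_1\cdots\lambda_n)^{-1}\le\lambda_n^{\sigma-\alpha}\ll\nu^{\sigma-\alpha}.$$
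So $J_P(\alpha)$ is finite by \eqref{sum}. If $P$ has multiplicity $s$, then $f(\xi)\ll_F\|\xi\|^{(n-1)/\sigma}$ on $P=1$, and hence $J_P(\alpha)\gg_F1/(\alpha-\sigma)$.

We have $\beta(H)\ll\min(H^n,H^{n-1})$. The usual continuation of the Riemann zeta function gives
$$\int_0^\infty\beta(H)H^{-\alpha-1}dH=\frac{\zeta(\alpha-n+1)}\alpha\qquad(n-1<\alpha<n).$$
Multiply \eqref{second} by $R^{-\alpha-1}$ and integrate over $R\ge1$. Extending the integral of the main term to $0<R<1$ costs $\ll\sum_PJ_P(n)/(n-\alpha)$. By Fubini's theorem, as $\alpha$ decreases to $\sigma$,
\begin{equation}\label{mellin}
\int_1^\infty E_F(R^d)R^{-\alpha-1}dR=\frac{2\zeta(\alpha-n+1)}\alpha\sum_PJ_P(\alpha)+O_F(1).
\end{equation}
Now $0<\sigma-n+1<1$, so $\zeta(\sigma-n+1)<0$. For $\alpha$ near $\sigma$, the right side of \eqref{mellin} is therefore at most $-c/(\alpha-\sigma)$, with $c>0$ depending on $F$. This forces $\liminf R^{-\sigma}E_F(R^d)\le-c$.
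\end{proof}

\section{Proof of Theorem 3}

In this section $s(F)=0$ and $d\ge3$. Thus $d_{n-1}=d$ for every $\bt$. We replace the partition into cones by a smooth one. Fix a smooth $\phi\ge0$ with compact support in $(-1,1)$ and $\sum_{k\in\Z}\phi(z-k)=1$. Put
$$w_\bt(\bx)=\prod_{i\le i'}\phi(\tau_i(\bx)-t_i),\qquad \widetilde E_\bt(R)=\sum_{\substack{\bx\in\Z^n\\0<f(\bx)\le R}}w_\bt(\bx)-\int_{0<f\le R}w_\bt.$$
Then $\sum_{\bt\in\TT}w_\bt=1$ wherever $F\ne0$, so $E_F(R^d)=\sum_\bt\widetilde E_\bt(R)$. Put also
$$\kappa(\bt)=\frac{\lambda_n^{1/d}}{\lambda_1\cdots\lambda_{n-1}}+\nu^{-1/d}.$$
Theorem 3 follows at once from the two statements
\begin{gather}
\widetilde E_\bt(R)\ll\kappa(\bt)R^{n-1-1/d}\qquad(R\ge1),\label{smooth}\\
\sum_{\bt\in\TT}\kappa(\bt)<\infty.\label{conv}
\end{gather}

\begin{proof}[Proof of \eqref{smooth}]
If $R<1$, the sum in $\widetilde E_\bt(R)$ is empty and the integral is $\ll(\lambda_1\cdots\lambda_n)^{-1}\ll\nu^{-1/d}$. By dyadic summation it therefore suffices to show that for $R\ge1$
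\begin{equation}\label{shell}
\widetilde E_\bt(R)-\widetilde E_\bt(R/2)\ll Y_1\cdots Y_{n-1}Y_n^{-1/d}+R^{n-2}\nu^{-1/d}.
\end{equation}
If $Y_n<1$, this follows from \eqref{cell} and Proposition 3(a). Indeed the volume is $\ll Y_1\cdots Y_{n-1}$, and so is the number of points if $k=n-1$. If $k\le n-2$, the number of points is $\ll R^{n-2}\nu^{-1/d}$.

Suppose $Y_n\ge1$. Substitute $\bx=\sum_jY_ju_j\bb_j$, and put
$$K_i(\bu)=L_i^\bt(\bx)/R,\qquad G(\bu)=\prod_iK_i(\bu)=F(\bx)/R^d.$$
By \eqref{basis}, $\max_i|K_i(\bu)|\asymp\|\bu\|$. Fix a smooth $\chi\ge0$ which is supported in $[\frac14,2]$ and equals $1$ on $[\frac12,1]$. Let $\Phi(\bu)=w_\bt(\bx)\chi(|G(\bu)|^{1/d})$.

On the support of $\Phi$ all $|K_i(\bu)|\asymp1$ by \eqref{cell}, and hence $\|\bu\|\asymp1$. Since
$$\tau_i(\bx)-t_i=\log\big(|K_i(\bu)|/|G(\bu)|^{1/d}\big)-\av\bt,$$
the derivatives of $\Phi$ of order at most $2$ are $\ll1$. Euler's identity gives $\|\nabla G\|\gg1$ on the support. For $\bu$ in the support and a unit vector $\bv$ we have
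$$G(\bu+z\bv)=G(\bu)\prod_i\big(1+zK_i(\bv)/K_i(\bu)\big).$$
One of the numbers $K_i(\bv)/K_i(\bu)$ has modulus $\gg1$, and so one of their elementary symmetric functions does too. Thus \eqref{contact} holds with $B\ll1$.

The indicator function of $2^{-d}<|G|\le1$ is
$$1_{G\le1}+1_{-G\le1}-1_{G\le2^{-d}}-1_{-G\le2^{-d}}.$$
Four applications of Proposition 4, with $Y=Y_n$, now give \eqref{shell}.
\end{proof}

\begin{proof}[Proof of \eqref{conv}]
By \eqref{sum} we need only consider the first term of $\kappa(\bt)$, which we call $\kappa_1(\bt)$. If $\lambda_{n-1}\ge\lambda_n^{1-1/(2d)}$, then Lemma 3(a) with $k=n-1$ and $k=n$ gives
$$\kappa_1(\bt)\le\lambda_n^{1/d}\lambda_{n-1}^{-1/(d-1)}\le\lambda_n^{-1/(2d(d-1))}\ll\nu^{-1/(2d(d-1))}.$$
These $\bt$ contribute a finite amount by \eqref{sum}. Let $\TT'$ be the set of the remaining $\bt$.

Write $\omega=\omega(\bt)$, and note that $|\bt|\le\omega+1$. Since $\av\bt-t_i\le(1-1/d)\omega$ for all $i$, we have
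\begin{equation}\label{upper}
\lambda_n\ll_Fe^{(1-1/d)\omega}.
\end{equation}
Let $W$ be a fixed rational subspace of dimension $k$ on which $F$ does not vanish identically. Lemma 1(b), applied to $F|_W$ and $\bu=\bt$, gives $k$ of the forms $L_i^\bt|_W$ whose determinant has modulus $\gg_{F,W}e^{\omega/d}$. By multilinearity this remains true when each form is replaced by a suitable one of its real and imaginary parts. So the unit ball of $\|\cdot\|_\bt$ meets $W$ in a set of volume $\ll_{F,W}e^{-\omega/d}$. By Minkowski's second theorem,
\begin{equation}\label{lower}
\lambda_1\cdots\lambda_k\gg_{F,W}e^{\omega/d}\qquad\text{whenever }A_k=W.
\end{equation}
Taking $W=\R^n$ gives $\lambda_n\gg_Fe^{\omega/(nd)}$. Hence
\begin{equation}\label{gap}
\lambda_n/\lambda_{n-1}>\lambda_n^{1/(2d)}\gg_Fe^{\omega/(2nd^2)}\qquad(\bt\in\TT').
\end{equation}

We claim that only finitely many hyperplanes $A_{n-1}$ occur for $\bt\in\TT'$. Suppose not, and take a sequence of $\bt\in\TT'$ with distinct $A_{n-1}$ and strictly increasing $\omega$. For each $\bt$, list the real and imaginary parts of the $L_i$ in order of increasing $t_i$, and retain those which are independent of their predecessors. This gives forms $K_1,\dots,K_n$ with real algebraic coefficients. Let $v_j=t_i-\av\bt$ if $K_j$ comes from $L_i$. Each $L_i$ is a linear combination of the $K_j$ with $v_j\le t_i-\av\bt$, and so
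$$\|\bx\|_\bt\asymp_F\max_je^{-v_j}|K_j(\bx)|.$$
Passing to a subsequence, we may assume that the $K_j$ are fixed and that $(v_j-\av\bv)/\omega$ tends to a limit $c_j$ for each $j$. Then $\sum c_j=0$, and with $Q=e^\omega$ we have
$$\max_jQ^{-c_j}|K_j(\bx)|=Q^{o(1)}e^{\av\bv}\|\bx\|_\bt$$
uniformly in $\bx$. By \eqref{gap}, for large $Q$ the parallelepiped of Lemma 6 satisfies the hypothesis of that lemma with $k=n-1$ and $\delta=1/(4nd^2)$. Moreover, any points attaining its first $n-1$ minima have $\|\bx\|_\bt<\lambda_n$, and hence span $A_{n-1}$. Lemma 6 now shows that the same $A_{n-1}$ occurs infinitely often. This contradiction proves the claim.

By the claim, \eqref{upper} and \eqref{lower}, we have $\kappa_1(\bt)\ll_Fe^{-\omega/d^2}$ on $\TT'$. This is summable, since $|\bt|\le\omega+1$.
\end{proof}

\section{Some Examples}

\subsection*{Theorem 1 is best possible}
Let $d>n\ge2$ and fix a form $F$ of finite type. For instance, one may take the norm of $X_1+\theta X_2+\dots+\theta^{n-1}X_n$, where $\Q(\theta)$ has degree $d$ and no intermediate fields. This is a non-degenerate norm form, and so it is of finite type (see [T1]). For positive integers $a$ and $k$, the form
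$$F_{a,k}=aF(X_1,\dots,X_{n-1},kX_n)$$
is of finite type, with $V(F_{a,k})=a^{-n/d}V(F)/k$ and $\mu(F_{a,k})\asymp_Fa$. When $m/a$ is large, the hyperplane $x_n=0$ contains $\gg_F(m/a)^{(n-1)/d}$ solutions. If $k$ exceeds a suitable multiple of $(m/a)^{1/d}$, it follows that
$$E_{F_{a,k}}(m)\gg_F\big(m/\mu(F_{a,k})\big)^{(n-1)/d}.$$

\subsection*{The logarithm in Theorem 2 is needed}
Let $q\ge n\ge3$. Let $\ell_1,\dots,\ell_{n-1}$ be the conjugates of $X_1+\theta X_2+\dots+\theta^{n-2}X_{n-1}$, where $\theta$ is a totally real algebraic integer of degree $n-1$. Put
$$F=X_n\prod_{j=1}^{n-1}\prod_{l=1}^q(\ell_j+lX_n).$$
Then $d=(n-1)q+1$, $s(F)=1$ and $\sigma=d/q$.

We check that $F$ is of essentially finite type. Let $W$ be a rational subspace of dimension $k\ge2$ on which $F$ does not vanish identically, and let $W_0=W\cap\{x_n=0\}$. By [T1, Proposition], it suffices to show that a space of linear forms on $W$ of dimension $r$, $1\le r<k$, contains fewer than $rd/k$ of the factors.

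If the space does not contain $X_n$, it contains at most one factor for each $j$, and $n-1<d/n$. Otherwise it contains $q|J|+1$ factors, where $J$ is the set of $j$ for which it contains $\ell_j$, and $|J|\le n-2$. The Galois group permutes the $\ell_j$ transitively and preserves linear independence on $W_0$. Averaging over the conjugates of a basis chosen among the $\ell_j|_{W_0}$, we see that the $\ell_j$ with $j\in J$ have rank at least $|J|(k-1)/(n-1)$ on $W_0$. Hence
$$r\ge1+\frac{|J|(k-1)}{n-1}\ge\frac{k|J|+1}{n-1},\qquad\text{and so}\qquad\frac{rd}k>q|J|+\frac qk\ge q|J|+1,$$
as required.

On the hyperplane $x_n=1$ we have $f\ll_F\prod_j(1+|\ell_j|)^{1/\sigma}$. Therefore $J_{X_n}(\alpha)\gg_F(\alpha-\sigma)^{1-n}$. By \eqref{mellin}, $E_F(m)$ is not $o\big(m^{(n-1)/(d-1)}(\log m)^{n-2}\big)$.

\subsection*{Theorem 3 is best possible for binary forms}
Let $F=X^d+2Y^d$ with $d\ge3$. This form is irreducible, hence of finite type. Suppose that $E_F(R^d)=o(R^{1-1/d})$. Write $\mathrm e(z)=e^{2\pi iz}$, let $\chi$ be as in Section 4, and for a weight $w$ put
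$$S_w(T)=\sum_{\bx\in\Z^2\setminus\{0\}}w(\bx)\chi(f(\bx)/T)\,\mathrm e(f(\bx)).$$
Since $\int\chi(R/T)\mathrm e(R)R\,dR\ll1$, partial summation gives $S_1(T)=o(T^{2-1/d})$.

Given $\varepsilon>0$, let $w$ be the sum of the $w_\bt$ over a finite subset of $\TT$. Take this subset so large that $w=1$ near the $X$-axis and the omitted $\kappa(\bt)$ have sum less than $\varepsilon$. By \eqref{smooth} and partial summation, $S_{1-w}(T)\ll\varepsilon T^{2-1/d}+1$. Hence
\begin{equation}\label{small}
\limsup_{T\to\infty}T^{1/d-2}|S_w(T)|\ll\varepsilon.
\end{equation}

On the other hand, Poisson summation gives
$$S_w(T)=T^2\sum_{\xi\in\Z^2}\int w(\bu)\chi(f(\bu))\,\mathrm e\big(T(f(\bu)-\xi\cdot\bu)\big)\,d\bu.$$
The amplitude is smooth, with compact support disjoint from $F=0$. By integration by parts, all but finitely many $\xi$ together contribute $O_w(1)$. For the others, only neighbourhoods of the rays on which $\nabla f=\xi$ contribute more than $O_w(1)$. If the curve $f=1$ has non-zero curvature on such a ray, stationary phase along the level curves of $f$ bounds the contribution by $O_w(T^{3/2})$.

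The Hessian of $F$ is a non-zero multiple of $(XY)^{d-2}$, so the curvature vanishes only on the axes. On the $Y$-axis, $\nabla f=(0,\pm2^{1/d})$ is not integral. On the $X$-axis, $\nabla f=(\pm1,0)$. Writing $\bu=\pm(r,rz)$ there, the phase is $Tr((1+2z^d)^{1/d}-1)$, which is asymptotic to $2Trz^d/d$ as $z\to0$. The two rays contribute equally, and we obtain
$$\lim_{T\to\infty}T^{1/d-2}S_w(T)=2\Big(\frac d2\Big)^{1/d}\int_0^\infty\chi(r)r^{1-1/d}dr\int_{-\infty}^\infty\mathrm e(z^d)\,dz.$$
The last integral has real part $2\Gamma(1+1/d)(2\pi)^{-1/d}\cos(\pi/(2d))>0$. So the limit is non-zero and independent of $\varepsilon$, contradicting \eqref{small}. Thus $E_F(m)$ is not $o(m^{1/d-1/d^2})$.

\subsection*{The saving in Theorem 3 has the right order in $d$}
Let $n\ge3$, let $k\ge2n$ be even, and put $h=(n-1)^2$ and $d=hk$. Let $\ell_1,\dots,\ell_h$ be the conjugates of $X_1+\theta X_2+\dots+\theta^{n-2}X_{n-1}$, where now $\theta$ is a totally real algebraic integer of degree $h$. Put
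$$F=\prod_{j=1}^h(X_n^k+\ell_j^k).$$
This form has no non-trivial rational zero. At a non-zero real point, at most $(n-2)k<d/n$ of its linear factors vanish. By H\"older's inequality, $|F|^{-\dim W/d}$ is integrable over the unit sphere of every non-zero rational subspace $W$. So $F$ is of finite type.

Let $R$ be a large integer and let $1/R\le\eta\le1$. The $\gg(\eta R)^{n-1}$ integer points $(\bx',R)$ with $0<|\bx'|\le\eta R$ satisfy $R^d<F\le R^d(1+O_F(\eta^k))$. Over this range of $m$, the main term increases by only $O_F(\eta^kR^n)$. Take $\eta^{k-n+1}=c/R$, with $c>0$ small in terms of $F$. Then at one end of the range
$$|E_F(m)|\gg_FR^{\,n-1-\frac{n-1}{k-n+1}}.$$
Since $(n-1)/(k-n+1)<2(n-1)^3/d$, the number $1/d^2$ in Theorem 3 cannot be replaced by $2(n-1)^3/d^2$ for these forms.

\end{document}
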